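\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Deterministic fully dynamic $(1+\eps)\Delta$-edge coloring:\\
polylogarithmic worst-case update time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to maintain a proper edge coloring of a graph of maximum degree
$\Delta$ under edge insertions and deletions. Randomized data structures achieve
$(1+\eps)\Delta$ colors with polylogarithmic update time. Deterministically, such
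an update time was known for general graphs only at the greedy threshold of
$2\Delta-1$ colors. The best result below the threshold, due to Christiansen
\cite{Chr26}, has amortized update time $2^{\tilde O(\sqrt{\log n})}$. We give a
deterministic data structure that uses $\lceil(1+\eps)\Delta\rceil$ colors and has
\emph{worst-case} update time $\eps^{-O(1)}\log^4 n$, for every $\Delta$ and every
$\eps\in(0,1]$. Its space is linear for fixed $\eps$. One of its components
maintains a $(\Delta+1)$-edge coloring in $\Delta^{O(1)}\log^3 n$ worst-case time,
improving the deterministic bound of $(\Delta+1)^{\tilde O(\sqrt{\log n})}$ in
\cite{Chr26}. Our main tool adapts the arc labels that Chekuri and Quanrud
\cite{CQ22} introduced for dynamic densest subgraph. Here the labels tell the
algorithm where to cut a long alternating path.
\end{abstract}

\section{Introduction}

The \emph{edge coloring problem} asks us to color the edges of a simple graph
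$G=(V,E)$ so that edges with a common endpoint receive different colors. A graph
of maximum degree $\Delta$ needs at least $\Delta$ colors, and Vizing
\cite{Viz64} proved that $\Delta+1$ colors are enough. For algorithms, the number
$2\Delta-1$ is an important threshold. With that many colors, every uncolored edge
has a color that is free at both of its ends. With fewer, coloring one more edge
can force changes far away from it.

Our subject is the \emph{fully dynamic} version of the problem. The graph has $n$
vertices, starts with no edges, and changes by edge insertions and deletions. A
data structure has to store a proper coloring after every update. At the threshold
this is well understood: Bhattacharya, Chakrabarty, Henzinger and Nanongkai
\cite{BCHN18} maintain $2\Delta-1$ colors deterministically in $O(\log\Delta)$
worst-case time. Below the threshold, the fast algorithms are randomized. Duan, He
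and Zhang \cite{DHZ19} maintain $(1+\eps)\Delta$ colors in polylogarithmic time
when $\Delta=\Omega(\eps^{-2}\log^2 n)$, and Christiansen \cite{Chr23} removed the
restriction on $\Delta$. Against an oblivious adversary, the expected update time
can be made $\eps^{-O(1)}$ once $\Delta$ is large enough \cite{BCPS24a,GP26}.

Much less is known without randomness. Christiansen \cite{Chr26} gave the first
deterministic data structure with sublinear update time that goes below
$2\Delta-1$ colors on all graphs. It uses $(1+\eps)\Delta$ colors and has amortized
update time $2^{\tilde O(\sqrt{\log n})}$, where $\tilde O$ hides factors of
$\log\log n$ and $\log(1/\eps)$. To our knowledge this is the best deterministic
bound. It leaves open whether polylogarithmic update time is possible without
randomness, even with amortization and even for constant $\Delta$.

\subsection{Motivation and contribution}

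An edge coloring is a schedule, and a dynamic edge coloring is also a common
subroutine of other dynamic algorithms. In both roles, later updates may depend on
the colors that were chosen, and a single slow update may be unacceptable. A
deterministic worst-case bound answers both concerns. We settle the question above
in this strong form. Let $\Delta\le n$ be a known upper bound on the degrees, and
let $m$ be the current number of edges. Our data structures are deterministic,
store the color of each edge explicitly, and have the following guarantees.
\begin{itemize}
\item For every $\eps\in(0,1]$ we maintain $\lceil(1+\eps)\Delta\rceil$ colors in
$\eps^{-O(1)}\log^4 n$ worst-case time per update and $\eps^{-O(1)}(m+n)$ space
(Theorem~\ref{thm:main}).
\item We maintain $\Delta+1$ colors in $\Delta^{O(1)}\log^3 n$ worst-case time per
update (Theorem~\ref{thm:small}). The previous deterministic worst-case bound was
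$(\Delta+1)^{\tilde O(\sqrt{\log n})}$ \cite{Chr26}.
\end{itemize}
The exponents of $\Delta$ and $1/\eps$ are large, and we have not tried to reduce
them. For example, our analysis of the second result gives $\Delta^{36}$. We do not
resolve whether $\Delta+1$ colors can be maintained in polylogarithmic time when
$\Delta$ is large.

\paragraph{Extensions:} For bipartite graphs of large degree the first bound
improves by a logarithmic factor, and parallel edges are allowed
(Theorem~\ref{thm:bip}). As in \cite{DHZ19,Chr26}, one can dispense with the known
degree bound by running one instance for each scale of the degree. The number of
colors then follows the current maximum degree, and the update time is
$\eps^{-O(1)}\log^5 n$ (Corollary~\ref{cor:current}).

\subsection{Technical overview in the context of related work}

Vizing's proof colors a new edge by exchanging two colors along an alternating
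path and then shifting colors around a vertex. The path can have $\Omega(n)$ edges.
A known remedy is to cut it: uncolor one of its first $L$ edges, exchange colors
only up to that edge, and start again from the edge just uncolored. This gives a
\emph{multi-step Vizing chain}. Such chains were developed in
\cite{DHZ19,SV19,GrP20,Ber22,Chr23,BD23}. They work because each step has about
$L$ possible continuations, whereas each location can be reached in one step from
only $\Delta^{O(1)}$ others. When $L$ is much larger than this number, random cuts
lead to a short path within $O(\log n)$ steps. A deterministic algorithm must find
good cuts without exploring a search tree of polynomial size. Christiansen
\cite{Chr26} does so by storing sets of chains of $\sqrt{\log n}$ steps. A change
of one color then affects $\Delta^{O(\sqrt{\log n})}$ of the stored sets.

We store no chains. We store one integer on each arc of the digraph of possible
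steps, following an idea of Chekuri and Quanrud \cite{CQ22}. They maintain an
orientation of small in-degree, building on \cite{KKPS14,SW20}, and put on each arc
a label that is an inexact record of the degree of its endpoint. A local condition
with \emph{multiplicative} slack ties the labels to the degrees. The slack has
three effects. A unit change in a degree requires attention to only a few labels.
Repairs follow a single path, which crosses a bounded number of scales. Finally, a
comparison of consecutive level sets turns the local condition into a global bound.

We do not call their data structure, but we build one on the same principle. Our
local condition lets a node raise the label of one incoming arc for every
\emph{two} outgoing arcs with a high label. The factor of two makes the level sets
shrink geometrically, so there are $O(\log n)$ levels. Different incoming arcs
respond at different thresholds, so a unit change affects at most one of them and
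repairs never branch. The labels give each node a level, and almost all steps out
of a node lead to lower levels. Such levels resemble the peeling decompositions of
\cite{BE10}, which were maintained with amortized bounds in \cite{BHNT15}. It is
the labels that give us a worst-case bound.

Descending through the levels is not sufficient, because a chain must also avoid
the edges that it has already recolored. We handle this by a depth-first search
with backtracking. Backtracking was used in the randomized algorithm of Bernshteyn
and Dhawan \cite{BD23}. Our search is deterministic: it avoids nodes that have many
blocked continuations, in the spirit of the counting arguments of
\cite{FFP88,Chr23}. We show that it backtracks at most once for every two forward
moves.

It remains to remove the dependence on $\Delta$. Randomized algorithms sample a
small palette \cite{DHZ19,Chr23}. Christiansen \cite{Chr26} uses a hierarchy of
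degree splitters, which also draws on lazy updates from the densest subgraph
literature. The number of changes multiplies from one layer of that hierarchy to
the next, and this is a second source of the $2^{\tilde O(\sqrt{\log n})}$ bound.
We split the degree in a single stage. In a bipartite graph, we permit alternating
paths only for pairs of colors that are close in a fixed expander. Each edge
reserves one such pair, and we limit the number of reservations of each missing
color. Then only $\eps^{-O(1)}$ reserved paths pass through any edge, whatever the
degree, so the same labels and the same search apply. We find a pair by the binary
search of \cite{BCHN18}. Reserving missing colors is reminiscent of the separable
collections of \cite{ABB25}. A classical vertex splitting argument \cite{dW71,KS87}
turns the bipartite coloring into a partition of a general graph into subgraphs of
degree $O(1/\eps)$, and we color those with the $(\Delta+1)$ algorithm.

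\subsection{Other related work}

In the static setting, a $(\Delta+1)$-edge coloring can be computed in randomized
near-linear time \cite{ABB25} and in deterministic almost-linear time \cite{ABB26}.
In the dynamic setting, polylogarithmic amortized time is known when the number of
extra colors is proportional to the arboricity \cite{BCPS24b,CRV24}. This can
exceed the greedy threshold on general graphs. Sadeh and Kaplan \cite{SK26} study
the \emph{recourse}, which is the number of edges recolored per update. Chang, He,
Li, Pettie and Uitto \cite{CHLPU20} showed that, for fixed large $\Delta$,
extending a given partial $(\Delta+1)$-coloring to one more edge can require
$\Omega(\log n)$ recolorings. Our $(\Delta+1)$ algorithm can extend any given
coloring and recolors $O(\log n)$ edges for fixed $\Delta$, so it matches that
bound.

\paragraph{Organization:} Section~\ref{sec:prelim} defines rays and locally
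consistent labels, and derives the global properties of the labels.
Section~\ref{sec:labels} maintains the labels, and Section~\ref{sec:search} uses
them to find chains. We apply these tools to graphs of small degree in
Section~\ref{sec:small} and to bipartite graphs of large degree in
Section~\ref{sec:bip}. Section~\ref{sec:general} combines the two.

\section{Preliminaries}\label{sec:prelim}

We work in the word RAM. All dictionaries are balanced search trees. We write
$N[v]$ for the set consisting of a vertex $v$ and its neighbors. The graph being
colored has \emph{vertices} and \emph{edges}, and our auxiliary digraphs have
\emph{nodes} and \emph{arcs}.

\subsection{Partial colorings and rays}

A \emph{partial coloring} assigns colors from $\{1,\dots,q\}$ to some of the edges,
so that colored edges with a common endpoint have different colors. A color is
\emph{missing} at $v$ if no edge at $v$ has it. For distinct colors $\gamma$ and
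$\delta$, consider the spanning subgraph formed by the edges with these two colors.
Its components, the \emph{$\{\gamma,\delta\}$-components}, are cycles, paths and
single vertices. Inspecting the three cases gives the following.

\begin{fact}\label{fact:two}
For each $\{\gamma,\delta\}$-component there are at most two pairs $(v,c)$ such
that $v$ is in the component, $c\in\{\gamma,\delta\}$, and $c$ is missing at $v$.
\end{fact}

Fix a length parameter $L$. If $\delta$ is missing at $v$ and $\gamma\ne\delta$,
then the $\{\gamma,\delta\}$-component of $v$ is a path that starts at $v$,
possibly with no edges. The \emph{ray} $R(v,\delta,\gamma)$ is its longest initial
segment with at most $L$ edges. A ray is \emph{long} if it has $L$ edges and
\emph{short} otherwise. A short ray is a whole component. Neither $\gamma$ nor
$\delta$ is missing at an interior vertex of a ray.

To \emph{flip} a short ray is to exchange the two colors on it. To flip a long ray
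\emph{up to} one of its edges $f$ is to uncolor $f$ and exchange the two colors on
the edges before $f$. Either operation yields a partial coloring in which $\gamma$
is missing at $v$. We also regard a single vertex as a short ray, whose flip does
nothing.

\subsection{Locally consistent labels}

Let $H$ be a digraph with arc set $A$, in which loops and parallel arcs are
allowed. Suppose that every in-degree is at most $D$. Let $\out(x)$ be the set of
arcs leaving $x$, and let $\Gamma(x)$ be the set of their heads. Give each arc $a$
a \emph{port} $p(a)\in\{1,\dots,D\}$, so that arcs with the same head have
different ports.

For a labeling $\varphi\colon A\to\mathbb{Z}_{\ge0}$, put
\[
A_k=\{a\in A:\varphi(a)\ge k\},\qquad d_k(x)=|A_k\cap\out(x)|.
\]
We call $\varphi$ \emph{locally consistent} if the following holds for every arc
$a$, with head $y$, and every $k\ge0$:
\begin{equation}\label{eq:local}
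a\in A_{k+1}\quad\Longleftrightarrow\quad d_k(y)\ge 2p(a).
\end{equation}
The \emph{level} of a node $x$ is $\ell(x)=\min\{k\ge0: d_k(x)<2D\}$. The next
lemma plays the role that the passage from local to global optimality plays in
\cite{CQ22}.

\begin{lemma}\label{lem:global}
For each choice of ports there is a unique locally consistent labeling. If
$1\le|A|\le N$, it has the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item All labels and levels are at most $1+\log_2N$.
\item Every node $x$ has fewer than $2D$ outgoing arcs whose head has level at
least $\ell(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Starting from $A_0=A$, rule \eqref{eq:local} determines the sets $A_1,A_2,\dots$ in
turn. We have $A_1\subseteq A_0$. If $A_{k}\subseteq A_{k-1}$, then
$d_k\le d_{k-1}$, and so $A_{k+1}\subseteq A_k$. The arcs entering $y$ have
distinct ports, so at most $d_k(y)/2$ of them are in $A_{k+1}$. Summing over $y$
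gives $|A_{k+1}|\le|A_k|/2$. Thus the sets are nested, and $A_k$ is empty for
$k>\log_2N$. This proves existence, uniqueness and (i).

For (ii), let $k=\ell(x)$, and let $a$ be an arc from $x$ to a node $y$ with
$\ell(y)\ge k$. We claim that $a\in A_k$. This is clear if $k=0$. Otherwise
$d_{k-1}(y)\ge2D\ge2p(a)$, and \eqref{eq:local} applies. Hence there are at most
$d_k(x)<2D$ such arcs.
\end{proof}

\section{Data structure for labels with worst-case updates}\label{sec:labels}

This section shows that locally consistent labels are cheap to maintain.

\begin{theorem}\label{thm:labels}
Let $H$ be a digraph that starts with no arcs and undergoes arc insertions and
deletions. Suppose that it always has at most $N$ arcs, in-degrees at most $D$, and
out-degrees at most $M$, where $N\ge2$ and $M\ge D$. Then ports and locally
consistent labels can be maintained in $O(M\log^2N)$ worst-case time per update and
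linear space. The level of a node can be computed in $O(M)$ time.
\end{theorem}

\subsection{High-level overview}

An inserted arc takes any free port at its head and keeps it until it is deleted.
Consider an update to an arc $a$. We use $\varphi,A_k,d_k$ for the state before the
update, and primes for the state after it. An arc that is absent has label $-1$.

The routine in Figure~\ref{fig:repair} computes the differences $A_k\sd A'_k$ for
$k=0,1,2,\dots$ in turn. A difference at index $k$ changes one number $d_k(y)$ by
one. This crosses the threshold of at most one arc entering $y$, and so causes at
most one difference at index $k+1$. The only other source of differences is $a$
itself.

\begin{figure}[t]
\begin{framed}\small
\noindent\texttt{repair}$(a)$\quad\emph{Called when $a$ is inserted or deleted.}
\begin{enumerate}[nosep]
\item Set $Z_0=\{a\}$. For $k=0,1,2,\dots$, while $Z_k\neq\emptyset$:
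\begin{enumerate}[nosep]
\item Let $Y$ consist of the head of $a$ and the tails of the arcs in $Z_k$.
\item For each $y\in Y$, compute $w(y)=|(A_k\sd Z_k)\cap\out(y)|$.
\item For each $y\in Y$ and each arc $b$ entering $y$ (counting $a$), put $b$ in
$Z_{k+1}$ if exactly one of the following holds: (i) $\varphi(b)\ge k+1$; (ii) $b$
is in the updated digraph and $w(y)\ge2p(b)$.
\end{enumerate}
\item For each $k$ and each $b\in Z_k$, add $1$ to the label of $b$ if $a$ was
inserted, and subtract $1$ if $a$ was deleted.
\end{enumerate}
\end{framed}
\vspace{-1em}
\caption{Restoring local consistency. Stored labels change only in the last step.}
\label{fig:repair}
\end{figure}

\subsection{Maintaining local consistency}

\begin{lemma}\label{lem:repair}
The routine \texttt{repair} computes $Z_k=A_k\sd A'_k$ for every $k$ that it
reaches, and it ends with the labeling $\varphi'$.
\end{lemma}

\begin{proof}
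The claim about $Z_0$ is clear. Suppose that it holds for $Z_k$. Then
$w(y)=d'_k(y)$, so conditions (i) and (ii) in the figure say that $b\in A_{k+1}$
and that $b\in A'_{k+1}$, respectively. An arc whose head $y$ is not in $Y$ is
different from $a$ and has $d_k(y)=d'_k(y)$. By \eqref{eq:local} it is not in
$A_{k+1}\sd A'_{k+1}$. Hence the claim holds for $Z_{k+1}$.

Suppose that the loop stops because $A_k=A'_k$. The arc $a$ is in only one of the
two digraphs, so it is in neither of these sets, and hence in no later set. By
\eqref{eq:local}, $A_j=A'_j$ for all $j\ge k$.

Finally, induction on $k$ using \eqref{eq:local} shows that $A_k\subseteq A'_k$ for
an insertion, and that $A_k\supseteq A'_k$ for a deletion. So the last step changes
each label by the correct amount.
\end{proof}

\subsection{Running time analysis}

\begin{lemma}\label{lem:nobranch}
For every $k$ we have $|Z_k|\le k+1$.
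\end{lemma}

\begin{proof}
The arcs entering a node $y$ have distinct integer thresholds $2p(b)$. So at most
$|d_k(y)-d'_k(y)|$ of them, other than $a$, are in $Z_{k+1}$. Therefore
$|Z_{k+1}|\le1+\sum_y|d_k(y)-d'_k(y)|\le1+|Z_k|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
Each node keeps lists of its incoming and outgoing arcs. In iteration $k$ we flag
the arcs of $Z_k$, and then each node of $Y$ takes $O(M)$ time. By
Lemma~\ref{lem:global} there are $O(\log N)$ iterations, and by
Lemma~\ref{lem:nobranch} each has $|Y|=O(\log N)$. The level of $x$ is $0$ if $x$
has fewer than $2D$ outgoing arcs. Otherwise it is one more than the $2D$-th
largest of their labels, which linear-time selection finds.
\end{proof}

\section{Finding short chains deterministically}\label{sec:search}

We next use the levels to find chains. We state the result abstractly, because we
need it twice. Let $H$, $D$, $M$ and $N$ be as in Theorem~\ref{thm:labels}. From
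now on,
\[
L=256D^3.
\]
A \emph{step system} on $H$ is a family of objects called \emph{steps}. Each step
$s$ has the following data.
\begin{itemize}[nosep]
\item An \emph{anchor} $x(s)$, which is a node.
\item A \emph{footprint} $Q(s)$, which is a set of at most $3L$ nodes.
\item A set of \emph{exits}, contained in $\Gamma(x(s))$. Either there are no
exits, and we call $s$ \emph{final}, or there are at least $L/2$.
\item For each exit $y$, a step $\nxt(s,y)$ with anchor $y$.
\end{itemize}
A \emph{chain} is a sequence of steps $s_0,\dots,s_r$ in which each $s_{i+1}$ is
$\nxt(s_i,y)$ for an exit $y$ of $s_i$, the step $s_r$ is final, and
\begin{equation}\label{eq:chain}
\Gamma(x(s_j))\cap Q(s_i)=\emptyset\qquad\text{whenever } j\ge i+2.
\end{equation}

\begin{theorem}\label{thm:search}
Suppose that $H$ has locally consistent labels, and that a step can be generated,
with its footprint and exits, in time $\tau$. Given any step $s_0$, one can find a
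chain that starts at $s_0$ and has $O(\log N)$ steps, in time
$O((\tau+M^2+LD)\log N)$.
\end{theorem}

\subsection{High-level overview}

The search is given in Figure~\ref{fig:search}. It keeps the beginning of a chain
on a stack. It also keeps a set $B$ of all nodes that have an arc into the
footprint of some step pushed so far. A node is \emph{crowded} if at least $L/4$ of
its outgoing arcs enter $B$. A node is \emph{visited} if it is the anchor of some
step pushed so far. A pop does not shrink $B$, so crowded and visited nodes stay
that way.

By refusing crowded nodes, the search ensures that most exits of the current step
respect \eqref{eq:chain}. A push can add about $LD$ nodes to $B$, but on average it
makes only $O(D^2)$ nodes crowded. A pop needs $\Omega(L)$ exits that are crowded
or visited. Since $L$ is large, pops are rare.

\begin{figure}[t]
\begin{framed}\small
\noindent\texttt{search}$(s_0)$
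\begin{enumerate}[nosep]
\item Push $s_0$ on an empty stack.
\item While the top step $s$ is not final:
\begin{enumerate}[nosep]
\item Look for an exit $y$ of $s$ such that
\begin{enumerate}[nosep,label=(S\arabic*)]
\item $\ell(y)<\ell(x(s))$,
\item $\Gamma(y)$ is disjoint from the footprints of all steps strictly below $s$
on the stack, and
\item $y$ is neither crowded nor visited.
\end{enumerate}
\item If there is such an exit, push $\nxt(s,y)$. Otherwise pop $s$.
\end{enumerate}
\item Return the stack.
\end{enumerate}
\end{framed}
\vspace{-1em}
\caption{Finding a chain. Pushing a step marks its anchor as visited, and adds to
$B$ every node with an arc into its footprint.}
\label{fig:search}
\end{figure}

\subsection{Bounding the number of pops}

\begin{lemma}\label{lem:pop}
When a step $s$ is popped, at least $L/8$ of its exits are crowded or visited.
\end{lemma}

\begin{proof}
The step has at least $L/2$ exits, and each violates (S1), (S2) or (S3). By
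Lemma~\ref{lem:global}(ii), fewer than $2D$ of them violate (S1). If $s$ is the
initial step, then none violates (S2). Otherwise, consider the moment just before
$s$ was pushed. The stack consisted of the steps that are now below $s$, so every
exit that violates (S2) was already in $B$. The node $x(s)$ was not crowded at that
moment. Hence fewer than $L/4$ exits violate (S2). This leaves at least
$L/4-2D\ge L/8$ exits that violate (S3).
\end{proof}

\begin{lemma}\label{lem:half}
At any moment, if there have been $T$ pushes and $P$ pops, then $P\le T/2$.
\end{lemma}

\begin{proof}
Footprints have at most $3L$ nodes and in-degrees are at most $D$, so
$|B|\le3LDT$. At most $D|B|$ arcs enter $B$. So the number of crowded nodes is at
most $4D|B|/L\le12D^2T$. There are $T$ visited nodes. Thus at most $13D^3T$ arcs
enter a node that is crowded or visited.

By (S3), the popped steps have distinct anchors. By Lemma~\ref{lem:pop}, each of
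these anchors is the tail of at least $L/8$ of the arcs just counted. Hence
$PL/8\le13D^3T$, and $P\le104T/256\le T/2$.
\end{proof}

\subsection{Running time analysis}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
By Lemma~\ref{lem:half}, the stack has $T-P\ge T/2$ steps, so it never becomes
empty. By (S1), the levels of the anchors strictly decrease up the stack, so it has
at most $\ell(x(s_0))+1$ steps. Hence $T\le2\ell(x(s_0))+2=O(\log N)$ throughout.
The search therefore stops, with a final step on top. By (S2), the stack is a chain.

Each node has flags that record whether it is visited and whether it is in $B$. It
also has a counter of the steps below the top whose footprints contain it. A push
or pop updates these in $O(LD)$ time. A step has at most $M$ exits, and testing one
takes $O(M)$ time. At the end we reset the flags and counters that were touched.
\end{proof}

\section{$(\Delta+1)$-edge coloring for small degree}\label{sec:small}

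Our first application reaches Vizing's bound.

\begin{theorem}\label{thm:small}
Let $G$ be a simple graph on $n$ vertices that starts with no edges and undergoes
edge insertions and deletions, with maximum degree always at most $\Delta\le n$. A
proper $(\Delta+1)$-edge coloring of $G$ can be maintained deterministically in
$\Delta^{O(1)}\log^3n$ worst-case time per update. Each update recolors
$\Delta^{O(1)}\log n$ edges. The data structure uses $\Delta^{O(1)}(m+1)$ space and
needs no preprocessing.
\end{theorem}

\subsection{High-level overview}

Let $q=\Delta+1$ and $D=q^3$, and let $\chi$ be the current partial coloring. Every
vertex $v$ has a missing color. Let $\mu(v)$ be the smallest one.

The nodes of the auxiliary digraph $H$ are the vertices of $G$. For every ray
$R(v,\delta,\gamma)$ of $\chi$, every $x\in N[v]$, and every vertex $z$ of the ray,
$H$ has an arc from $x$ to $z$. In particular $N[x]\subseteq\Gamma(x)$. Walks in
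$H$ correspond to the stepping processes of \cite{Chr26}.

By Fact~\ref{fact:two}, a vertex lies on at most two rays for each pair of colors.
So the in-degrees of $H$ are at most $2\binom q2q\le D$. The out-degrees are at
most $M=q^3(L+1)$. We maintain labels on $H$ by Theorem~\ref{thm:labels}.

To delete an edge we just remove it. To insert an edge we add it uncolored, update
$H$, find a chain, and then recolor along the chain. The whole chain is computed
from $\chi$ before any color changes.

\subsection{The step system}

The construction of steps is a version of Vizing's fan argument, with the
modification for later steps that was introduced in \cite{GrP20,Ber22}. We give it
in full. A step is determined by its anchor $x$ and an edge $f=xy_0$, in one of two
situations.
\begin{itemize}[nosep]
\item In the \emph{initial} step, $f$ is the new uncolored edge.
\item Any other step has a \emph{parent} step, and $x$ and $y_0$ are interior
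vertices of the ray of the parent. We write $\beta=\chi(f)$, and we write $\alpha$
for the other color of that ray.
\end{itemize}
The step consists of a \emph{fan} $y_0,\dots,y_k$, a color $\gamma$, and a ray $R$
that starts at $y_k$. To construct them, for $j=0,1,2,\dots$ put $\delta=\mu(y_j)$
and apply the first rule that fits. In the initial step, ignore the references to
$\alpha$ and $\beta$.
\begin{enumerate}[label=(F\arabic*)]
\item If $\delta$ is missing at $x$ or $\delta=\beta$, stop with $k=j$ and
$\gamma=\delta$. Let $R$ be the single vertex $y_j$.
\item If $\delta=\alpha$, stop with $k=j$, $\gamma=\beta$ and
$R=R(y_j,\alpha,\beta)$.
\item If $\delta=\mu(y_h)$ for some $h<j$, stop with $\gamma=\mu(x)$. Take $k=h$ if
$R(y_h,\delta,\gamma)$ does not contain $x$, and $k=j$ if it does. Let
$R=R(y_k,\delta,\gamma)$.
\item Otherwise let $xy_{j+1}$ be the edge at $x$ with color $\delta$, and
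continue.
\end{enumerate}
The edges chosen in (F4) have distinct colors and differ from $f$. Since $G$ is
simple, the vertices $y_j$ are distinct, and the construction stops.

The footprint of the step is $N[x]\cup V(R)$. It has at most $3L$ nodes and is
contained in $\Gamma(x)$. If $R$ is short, the step is final. Otherwise let $P$ be
the two-colored component that contains $R$, and let $z$ be the end of $P$ other
than $y_k$. The exits are the interior vertices $x'$ of $R$ such that
\begin{enumerate}[label=(E\arabic*),nosep]
\item $\Gamma(x')\cap N[x]=\emptyset$, and
\item if $P$ has at most $2L$ edges, then $z\notin N[x']$.
\end{enumerate}
They lie in $\Gamma(x)$, and there are at least $L-1-qD-q\ge L/2$ of them.

For an exit $x'$, the next step has anchor $x'$, and its edge $y'_0x'$ is the edge
of $R$ just before $x'$. By (E1), $y'_0\ne y_k$. So $y'_0$ is also an interior
vertex of $R$, as required. We have thus defined a step system, and a step can be
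generated in $\Delta^{O(1)}$ time.

\begin{lemma}\label{lem:step}
Every step has the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item For $h<k$ we have $\chi(xy_{h+1})=\mu(y_h)$. No edge at $x$ other than $f$
has color $\gamma$.
\item If the step has a parent and stops by (F2) or (F3), then either neither color
of $R$ is in $\{\alpha,\beta\}$, or $R$ has no vertex in common with the ray of the
parent.
\item The ray $R$ does not contain $x$. It does not contain any $y_h$ with $h<k$
and $\mu(y_h)\in\{\gamma,\mu(y_k)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the rules. It implies that $\mu(y_h)\ne\gamma$ for
$h<k$. If the step stops by (F1), then (ii) is vacuous and (iii) is trivial.

Suppose that it stops by (F2). Let $R^-$ be the ray of the parent, and let $P$ be
the $\{\alpha,\beta\}$-component that contains it. Suppose that $R$ meets $R^-$.
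Then $y_k$ lies on $P$, and it is an end of $P$ because it misses $\alpha$. The
vertex $x$ is an exit of the parent, and $y_k\in N[x]\subseteq\Gamma(x)$. By (E1),
$y_k$ is not the first vertex of $R^-$, so it is the other end of $P$. By (E2), $P$
has more than $2L$ edges. But then the rays from the two ends of $P$ are disjoint,
a contradiction. This proves (ii), and it shows that $x\notin R$, since $x\in R^-$.
For $h<k$ we have $\mu(y_h)\notin\{\alpha,\beta\}$, because the construction did
not stop at $h$. So (iii) holds.

Suppose that it stops by (F3), with indices $h<j$. If there is a parent, then
$\delta\notin\{\alpha,\beta\}$ because (F1) and (F2) did not apply. Also
$\gamma=\mu(x)\notin\{\alpha,\beta\}$, because $x$ is interior to $R^-$. This
proves (ii). The colors $\mu(y_0),\dots,\mu(y_{j-1})$ are distinct and differ from
$\gamma$. So if $k=h$, then (iii) holds by the choice of $k$. If $k=j$, then $x$
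and $y_h$ lie in one $\{\gamma,\delta\}$-component. Each of $x$, $y_h$ and $y_j$
misses $\gamma$ or $\delta$. By Fact~\ref{fact:two}, $y_j$ lies in another
component. So $R$ contains neither $x$ nor $y_h$, and (iii) holds.
\end{proof}

\subsection{Maintaining a proper coloring}

Let $s_0,\dots,s_r$ be a chain from the initial step, and let $f_i$ be the edge of
$s_i$. We \emph{execute} the steps in order. To execute $s_i$, first flip its ray,
up to $f_{i+1}$ if $i<r$. Then \emph{rotate} its fan: give $xy_h$ the color
$\mu(y_h)$ for each $h<k$, and give $xy_k$ the color $\gamma$. Here $\mu$ still
refers to $\chi$.

\begin{lemma}\label{lem:exec}
If $f_0$ is the only uncolored edge of $\chi$, then executing the chain yields a
proper coloring of all edges.
\end{lemma}

\begin{proof}
Let $\psi$ be the coloring just before $s_i$ is executed. We show by induction that
$\psi$ is a partial coloring whose only uncolored edge is $f_i$. Use the notation
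$x,f,y_h,\gamma,R$ for $s_i$. We first establish three claims.
\begin{enumerate}[label=(\alph*),nosep]
\item The edges at $x$ other than $f$ have the same colors in $\psi$ and $\chi$.
\item For $h\le k$, the color $\mu(y_h)$ is missing at $y_h$ in $\psi$.
\item If $s_i$ stops by (F2) or (F3), then $R$ is also a ray of $\psi$, with the
same start and colors.
\end{enumerate}
They are trivial for $i=0$, so let $i\ge1$, and let $R^-$ be the ray of $s_{i-1}$.
Executing a step changes only edges with both ends in its footprint. By
\eqref{eq:chain}, the steps before $s_{i-1}$ changed no edge incident to
$\Gamma(x)$. By (E1), neither did the rotation in $s_{i-1}$. So if an edge incident
to $\Gamma(x)$ differs between $\chi$ and $\psi$, then it lies on $R^-$, at or
before $f$. In each of the two colorings it has color $\alpha$, color $\beta$, or
no color.

The only such edge at $x$ is $f$, which gives (a). If such an edge is incident to
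$y_h$, then $y_h$ comes before $x$ on $R^-$. By (E1) it is not the first vertex of
$R^-$, so it is interior, and $\mu(y_h)\notin\{\alpha,\beta\}$. This gives (b).
Finally, $V(R)\subseteq\Gamma(x)$. So Lemma~\ref{lem:step}(ii) shows that, at each
vertex of $R$, the edges with the colors of $R$ are the same in $\chi$ and $\psi$.
This gives (c).

By (c) the flip is valid, and afterwards $\gamma$ is missing at $y_k$. In the case
of (F1) this follows from (b) instead. By Lemma~\ref{lem:step}(iii), the flip
changes no edge at $x$, and it leaves $\mu(y_h)$ missing at $y_h$ for each $h<k$.
So each color assigned by the rotation is missing at the corresponding $y_h$. By
(a) and Lemma~\ref{lem:step}(i), these colors are distinct, and none of them
appears on an edge at $x$ outside the fan. Hence the rotation yields a partial
coloring in which $f$ is colored. If $i<r$, the only uncolored edge is now
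$f_{i+1}$. If $i=r$, there is none.
\end{proof}

\subsection{Running time analysis}

An \emph{elementary operation} inserts or deletes an uncolored edge, or colors or
uncolors one edge while keeping a partial coloring.

\begin{lemma}\label{lem:elem}
After an elementary operation, $H$ and its labels can be updated in
$\Delta^{O(1)}\log^2n$ time.
\end{lemma}

\begin{proof}
The arcs leaving $x$ are determined by the edges incident to $\Gamma(x)$ and their
colors. So an operation on an edge $uv$ affects only those nodes that had an arc to
$u$ or $v$. There are at most $2D$ of them, and we find them from the lists of
incoming arcs. We delete all of their outgoing arcs, and then insert the new ones.
Every intermediate digraph is a subgraph of the old or the new $H$, so the degree
bounds hold throughout. This makes $O(DM)$ calls to Theorem~\ref{thm:labels}, with
$N=nD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
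A deletion takes two elementary operations. An insertion takes one, followed by a
search. By Theorem~\ref{thm:search}, the search takes $\Delta^{O(1)}\log n$ time
and returns $O(\log n)$ steps. Each step changes at most $L+\Delta$ edges. We
execute it by uncoloring these edges and then giving them their new colors, which
takes $O(L)$ elementary operations. Correctness follows from Lemma~\ref{lem:exec},
and the time bound from Lemma~\ref{lem:elem}.

An isolated vertex of $G$ is incident only to loops in $H$, so we need not store
it. We create a node, with its loops, when the vertex receives an edge, and we
remove it when the vertex becomes isolated. A dictionary maps vertices to nodes.
This gives the space bound and removes the need for preprocessing.
\end{proof}

\section{Improved updates for bipartite graphs of large degree}\label{sec:bip}

The digraph of Section~\ref{sec:small} has in-degree polynomial in $\Delta$. For a
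bipartite graph with some spare colors, we now construct a digraph whose in-degree
does not depend on the degree.

\begin{theorem}\label{thm:bip}
Let $\eta\in(0,1/10]$, and let $t\ge4/\eta^2$ be an integer. Let $G$ be a bipartite
multigraph on $n$ vertices, with fixed left and right sides, that starts with no
edges and undergoes edge insertions and deletions. Suppose that its maximum degree
is always at most $t$. A proper edge coloring from a fixed palette of at most
$(1+3\eta)t$ colors can be maintained deterministically in $\eta^{-O(1)}\log^3(nt)$
worst-case time per update. Each update recolors $\eta^{-O(1)}\log(nt)$ edges. The
data structure uses $\eta^{-O(1)}(m+1)$ space.
\end{theorem}

\subsection{High-level overview}

In a bipartite graph no fan is needed. To color $uw$, it is enough to choose
$\gamma$ missing at $u$ and $\delta$ missing at $w$, and to flip the path from $w$.
Two things make the in-degree large if this choice is unrestricted. An edge lies on
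a different path for each choice of a second color, and one path may be chosen by
every edge at its first vertex. We remove the first problem by allowing only a
sparse set of pairs of colors. We remove the second by having each edge choose its
pair in advance, with a limit on how often a missing color is chosen.

\subsection{Maintaining reservations}

Let $\sigma=\lceil\sqrt{(1+\eta)t}\,\rceil$ and $q=\sigma^2$. Then
\[
(1+\eta)t\le q\le(1+\eta)t+4\sqrt t\le(1+3\eta)t\le2t.
\]
We identify the colors with $\mathbb{Z}_\sigma^2$ and use the following published
result, due to Margulis and to Gabber and Galil \cite{GG81}; see
\cite[Theorem~8.2]{HLW06}. For every $\sigma$ there is an $8$-regular undirected
multigraph on $\mathbb{Z}_\sigma^2$ in which all eigenvalues but the largest have
absolute value at most $5\sqrt2$. The neighbors of a vertex can be listed with
$O(1)$ arithmetic operations.

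Let $X$ be the $\rho$-th power of this graph, where $\rho$ is the least integer for
which $\lambda=(5\sqrt2/8)^\rho$ satisfies $\lambda^2<\eta/8$. The degree of $X$ is
$d=8^\rho=\eta^{-O(1)}$. Two colors, possibly equal, are \emph{compatible} if they
have a common neighbor in $X$. Each color is compatible with at most $d^2$ colors.

\begin{lemma}\label{lem:expander}
If $S$ is a set of at least $\eta t/2$ colors, then fewer than $q/2$ colors have no
$X$-neighbor in $S$.
\end{lemma}

\begin{proof}
Let $U$ be the set of these colors. There are no edges between $S$ and $U$, so the
expander mixing lemma \cite[Lemma~2.5]{HLW06} gives
$d|S||U|/q\le\lambda d\sqrt{|S||U|}$. Thus $|S||U|\le\lambda^2q^2$. Since
$|S|\ge\eta q/4$, we get $|U|\le4\lambda^2q/\eta<q/2$.
\end{proof}

A \emph{slot} is a pair $(v,c)$ of a vertex and a color. Its \emph{content} is the
edge at $v$ with color $c$, and it is \emph{empty} if there is no such edge. Let
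$b=\lceil2/\eta\rceil$. We maintain the following invariant.
\begin{quote}\itshape
Every edge $e=uw$, colored or not, with $u$ on the left and $w$ on the right,
reserves two empty slots $(u,\gamma_e)$ and $(w,\delta_e)$, where $\gamma_e$ and
$\delta_e$ are compatible. No slot is reserved by more than $b$ edges.
\end{quote}
A color $c$ is \emph{available} at $v$ if $(v,c)$ is empty and has fewer than $b$
reservations.

\begin{lemma}\label{lem:reserve}
For any $u$ and $w$ there are compatible colors available at $u$ and at $w$,
respectively. Such a pair can be found in $\eta^{-O(1)}\log^2(nt)$ time. The
auxiliary data for this take $\eta^{-O(1)}\log(nt)$ time to update when a slot
changes, and they use $\eta^{-O(1)}m$ space.
\end{lemma}

\begin{proof}
At a vertex $v$, at most $t$ slots are nonempty, and at most $t/b$ slots have $b$
reservations. So at least $q-t-t/b\ge\eta t/2$ colors are available. Let $U_v$ be
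the set of colors with no $X$-neighbor available at $v$. By
Lemma~\ref{lem:expander}, $|U_v|<q/2$.

For each color we count its $X$-edges to colors that are not available at $v$, and
we store the nonzero counts. The set $U_v$ consists of the colors whose count is
$d$. We keep $U_v$ in a search tree with subtree sizes. A change to one slot alters
at most $d$ counts. At most $2\deg(v)$ colors are unavailable at $v$, which gives
the space bound.

To find a pair we use binary search, as in \cite{BCHN18}. We keep an interval $I$
of colors with $|U_u\cap I|+|U_w\cap I|<|I|$, starting with all colors. One of the
two halves of $I$ always inherits this inequality. After $O(\log q)$ rounds of
range counting we reach a color outside $U_u\cup U_w$. Among its $d$ neighbors are
a color available at $u$ and a color available at $w$.
\end{proof}

\subsection{Maintaining a proper coloring}

Let $D=2bd^2$. For an edge $e=uw$, let $R(e)=R(w,\delta_e,\gamma_e)$ if
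$\gamma_e\ne\delta_e$, and let $R(e)$ be the single vertex $w$ otherwise. This ray
enters the left side only along edges of color $\gamma_e$, so it does not contain
$u$. Put
\[
Q(e)=\bigl(\{u\}\cup V(R(e))\bigr)\times\{\gamma_e,\delta_e\}.
\]
This set of at most $3L$ slots includes the two that $e$ reserves. The contents of
these slots determine $R(e)$.

The nodes of $H$ are now the edges and the slots. There is one arc from each edge
$e$ to each slot in $Q(e)$, and one to each edge of $R(e)$. Slots have no outgoing
arcs, and we store only those with an incoming arc. The out-degrees are at most
$M=4L$.

\begin{lemma}\label{lem:indeg}
Every node of $H$ has in-degree at most $D$.
\end{lemma}

\begin{proof}
Suppose that $e=uw$ has an arc to a slot $(v,c)$. Then
$\{\gamma_e,\delta_e\}=\{c,c'\}$ for one of the at most $d^2$ colors $c'$
compatible with $c$. Fix $c'$. If $c'=c$, then $e$ reserves $(v,c)$, and there are
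at most $b$ such edges. If $c'\ne c$, then $u$ or $w$ lies in the
$\{c,c'\}$-component of $v$. So $e$ reserves an empty slot whose vertex is in this
component and whose color is $c$ or $c'$. By Fact~\ref{fact:two} there are at most
two such slots, and hence at most $2b$ such edges. This proves the bound for slots.

An uncolored edge has no incoming arc. If $f$ has color $c$ and an endpoint $v$,
then every edge with an arc to $f$ also has an arc to $(v,c)$. So the bound holds
for edges too.
\end{proof}

The step system has one step for each edge $e$, with anchor $e$ and footprint
$Q(e)$. The step is final if $R(e)$ is short. Otherwise its exits are the $L-2$
edges of $R(e)$ other than the first and the last, and an exit leads to its own
step.

Let $e_0$ be the only uncolored edge, and let $e_0,\dots,e_r$ be the anchors of a
chain. We record their rays and reserved colors, and then execute the steps in
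order. To execute step $i$, flip $R(e_i)$, up to $e_{i+1}$ if $i<r$, and give $e_i$
the color $\gamma_{e_i}$.

\begin{lemma}\label{lem:bipexec}
Executing the chain yields a proper coloring of all edges.
\end{lemma}

\begin{proof}
We first show that the footprints are pairwise disjoint. For steps that are not
consecutive, this follows from \eqref{eq:chain} and $Q(e)\subseteq\Gamma(e)$. For
consecutive steps, both ends of $e_{i+1}$ are interior vertices of $R(e_i)$. So
neither color reserved by $e_i$ is missing at them, and $e_{i+1}$ reserves other
colors.

Executing step $i$ changes the contents of slots only in $Q(e_i)$. So when step $i$
begins, the slots in $Q(e_i)$ have their original contents. Write $e_i=uw$. Then
$R(e_i)$ is a ray of the current coloring, and $\gamma_{e_i}$ is missing at $u$.
The flip makes $\gamma_{e_i}$ missing at $w$ and changes no edge at $u$. Hence
$e_i$, which by induction is the only edge that was uncolored, can take this color.
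Afterwards the only uncolored edge is $e_{i+1}$ if $i<r$, and there is none if
$i=r$.
\end{proof}

\subsection{Running time analysis}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
The digraph has at most $N=ntM$ arcs, and $\log N=O(\log(nt))$. We first bound the
cost of an elementary operation. To insert an uncolored edge, we make its
reservations by Lemma~\ref{lem:reserve} and add its outgoing arcs. To delete one,
we remove its arcs and release its reservations.

Coloring or uncoloring an edge changes the contents of two slots. Let $F$ be the
set of edges with an arc to one of them, so that $|F|\le2D$. An edge outside $F$
keeps valid reservations and the same ray. We remove the outgoing arcs of the edges
in $F$ and release their reservations. Then we make the change of color, make new
reservations for $F$, and insert the new arcs. Every intermediate digraph is a
subgraph of the old or the new $H$, so Lemma~\ref{lem:indeg} bounds its in-degrees.

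Thus an elementary operation makes $O(D)$ reservations, and $O(DM)$ dictionary
operations and arc updates. By Lemma~\ref{lem:reserve} and
Theorem~\ref{thm:labels}, it takes $\eta^{-O(1)}\log^2(nt)$ time.

A deletion consists of two elementary operations. An insertion consists of one,
then a search, and then the execution of $O(\log N)$ steps, each of which takes
$O(L)$ elementary operations. Theorem~\ref{thm:search} and Lemma~\ref{lem:bipexec}
complete the proof. All stored data are attached to edges, to their endpoints, or
to slots in their footprints, which gives the space bound.
\end{proof}

\section{Extending to general graphs}\label{sec:general}

We now combine the two data structures to obtain the main result.

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1]$. Let $G$ be a simple graph on $n$ vertices that starts with no
edges and undergoes edge insertions and deletions, with maximum degree always at
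most $\Delta\le n$. A proper edge coloring of $G$ with at most
$\lceil(1+\eps)\Delta\rceil$ colors can be maintained deterministically in
$\eps^{-O(1)}\log^4n$ worst-case time per update. Each update recolors
$\eps^{-O(1)}\log^2n$ edges. The data structure uses $\eps^{-O(1)}(m+n)$ space.
\end{theorem}

\begin{proof}
Let $\eta=\eps/10$. If $\Delta<5/\eta^3$, then Theorem~\ref{thm:small} gives the
result. Otherwise let $t=\lfloor\eta\Delta\rfloor$, so that $t\ge4/\eta^2$.

Direct each edge toward its endpoint of larger index. Each vertex divides its
outgoing edges into groups, all of size $t$ except that the last may be smaller. It
divides its incoming edges in the same way. A new edge joins the last group at each
end, or starts a new group if that one is full. When a deletion leaves a gap in an
earlier group, an edge from the last group fills it.

Let $G'$ be the bipartite graph whose left vertices are the outgoing groups and
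whose right vertices are the incoming groups. Each edge of $G$ joins the two groups
that contain it. Then $G'$ has $O(n/\eta)$ vertices and maximum degree at most $t$.
An update to $G$ causes $O(1)$ updates to $G'$, of which we perform the deletions
first. We color $G'$ with $q\le(1+3\eta)t$ colors by Theorem~\ref{thm:bip}.

Let $G_c$ be the subgraph of $G$ formed by the edges that have color $c$ in $G'$. A
vertex has at most $\Delta'=\lfloor\Delta/t\rfloor+2=O(1/\eta)$ nonempty groups,
and each group contains at most one edge of $G_c$. So $G_c$ is a simple graph of
maximum degree at most $\Delta'$. We color each nonempty $G_c$ by
Theorem~\ref{thm:small}, with its own palette of $\Delta'+1$ colors. The result is
a proper coloring of $G$, and the number of colors is at most
\[
q(\Delta'+1)\le(1+3\eta)(\Delta+3t)\le(1+3\eta)^2\Delta\le(1+\eps)\Delta.
\]

An update to $G$ takes $\eta^{-O(1)}\log^3n$ time in $G'$, and it changes the class
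$c$ of $\eta^{-O(1)}\log n$ edges. We delete all of these edges from their old
classes and then insert them into their new ones. In this order the bound $\Delta'$
is never exceeded. Each of these operations takes $\eta^{-O(1)}\log^3n$ time and
recolors $\eta^{-O(1)}\log n$ edges. The classes partition the edges, so the space
bounds add up as claimed.
\end{proof}

Finally we remove the known bound on the degree, by running one instance per scale
as in \cite{DHZ19,Chr26}. The coloring is then accessed by queries. When the
maximum degree moves to another scale, the answers may change for all edges at once.

\begin{corollary}\label{cor:current}
Let $\eps\in(0,1]$. There is a deterministic data structure for a fully dynamic
simple graph, with worst-case update time $\eps^{-O(1)}\log^5n$, that reports the
color of any given edge in $O(\log n)$ time. Between updates, the reported colors
form a proper coloring with at most $\lceil(1+\eps)\widehat\Delta\rceil$ colors,
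where $\widehat\Delta$ is the current maximum degree.
\end{corollary}

\begin{proof}
Let $\eta=\eps/3$. Put $\Delta_1=1$ and
$\Delta_{j+1}=\min\{n,\max\{\Delta_j+1,\lfloor(1+\eta)\Delta_j\rfloor\}\}$. The
sequence reaches $n$ after $O(\eta^{-1}\log n)$ terms. Each vertex $v$ numbers its
edges from $1$ to $\deg(v)$. When an edge is deleted, the last edge takes over its
number. Let $G^j$ consist of the edges whose numbers at both ends are at most
$\Delta_j$. Then $G^j$ has maximum degree at most $\Delta_j$, and an update to $G$
causes $O(1)$ updates to it, of which we perform the deletion first. We color every
$G^j$ by Theorem~\ref{thm:main}, with parameter $\eta$.

We keep the degrees in a heap, and we answer queries from $G^j$ for the least $j$
with $\Delta_j\ge\widehat\Delta$. For this $j$ we have $G^j=G$. If $G$ has an edge,
then also $\Delta_j\le(1+\eta)\widehat\Delta$. So the number of colors is at most
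$\lceil(1+\eta)^2\widehat\Delta\rceil\le\lceil(1+\eps)\widehat\Delta\rceil$.
\end{proof}

\end{document}
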